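\documentclass{amsart}
\usepackage{amssymb,tikz-cd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Cdp}{\mathcal{C}^{\mathrm{dp}}}
\newcommand{\Cnull}{\mathcal{C}^{\varphi=0}}
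\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cCAlg}{\mathrm{cCAlg}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\hSym}{\widehat{\mathrm{Sym}}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\nat}{nat}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\triv}{triv}
\DeclareMathOperator{\Cof}{Cof}
\DeclareMathOperator{\LEq}{LEq}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\CE}{CE}

\begin{document}
\title{On Divided Powers and the Frobenius of $\E_\infty$-Coalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a divided power structure on a bounded below $\E_\infty$-coalgebra in $p$-complete spectra is the same datum as a coherent nullhomotopy of its Frobenius. It follows that simply connected $p$-complete spectral Lie algebras are equivalent to simply connected coalgebras with null Frobenius, and that the Frobenius kernel of a simply connected coalgebra is the homology of its tangent Lie algebra. We also show that a connected, formally \'etale coalgebra has invertible Frobenius. Hence a simply connected, formally \'etale $\F_p$-coalgebra of finite type is a form of the homology of a space, which is a converse to a theorem of Riedel.
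\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Coalgebras in spectra have two main sources, namely the homology of spaces and the homology of spectral Lie algebras. The first class has been studied through the Frobenius, which acts on it as the identity. In this paper we show that the second class is exactly the locus where the Frobenius vanishes, and we apply this point of view to deformation theory.

\subsection{Overview}

Fix a prime $p$ and write $\bS$ for the $p$-complete sphere. For $n\geq 2$ the spectrum $\bS\oplus\Sigma^n\bS$ underlies two familiar coalgebras. One is the suspension spectrum of $S^n$. The other is the Chevalley--Eilenberg homology of the free spectral Lie algebra on $\Sigma^n\bS$. Their rational analogues agree, as they must by Quillen's theorem \cite{quillen}. Over the sphere they are told apart by the \emph{Frobenius}
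\begin{equation}\label{frob}
\varphi\colon C\longrightarrow (C^{\otimes p})^{hC_p}\longrightarrow (C^{\otimes p})^{tC_p}\simeq C,
\end{equation}
which is defined for every bounded below, $p$-complete coalgebra $C$. On the reduced part of the first example it is the identity, and on that of the second it is zero.

The coalgebras produced by Koszul duality carry an extra structure, called \emph{divided powers} \cite{fg,heuts}. It consists of lifts of the comultiplications along the norm maps
\[ (C^{\otimes m})_{h\Sigma_m}\longrightarrow (C^{\otimes m})^{h\Sigma_m} \]
for all $m\geq 2$, together with coherences relating all arities. The lift in arity $p$ forces $\varphi$ to vanish. Our main result says that the whole structure is accounted for by the vanishing of this one operation.

To state it, let $\cC$ be the category of non-counital $\E_\infty$-coalgebras in bounded below, $p$-complete spectra, and let $\Cdp$ be the corresponding category of coalgebras with divided powers. Nikolaus \cite{nik} has refined the Frobenius to an action of $B\N$ on coalgebras. This makes $\cC$ linear over the pointed monoid $\N_+=\{0,1,\varphi,\varphi^2,\dots\}$, so we can form its fiber at $\varphi=0$. Precisely, $\Cnull$ is the category of modules in $\cC$ over the quotient $\N_+/\varphi=\{0,1\}$. We call its objects \emph{Frobenius-null} coalgebras.

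\begin{mainthm}\label{thmA}
The forgetful functor $\iota\colon\Cdp\to\cC$ admits an essentially unique lift to $\Cnull$, and this lift is an equivalence of categories
\[ \Cdp\xrightarrow{\ \sim\ }\Cnull. \]
In particular $\iota$ has a left adjoint, which sends a coalgebra $C$ to the cofiber $C/\varphi$ of its Frobenius.
\end{mainthm}

There is no hypothesis of finite type, connectedness or conilpotence. An algebraic shadow of the theorem is the observation that in a $p$-torsion free $\delta$-ring, an element with $\varphi(x)=0$ has a divided $p$-th power $x^p/p=-\delta(x)$. Together with Koszul duality, Theorem~\ref{thmA} gives a version of Quillen's theorem over the sphere.

\begin{mainthm}\label{thmB}
Chevalley--Eilenberg homology induces an equivalence
\[ \CE\colon \Lie_{\geq 2}\xrightarrow{\ \sim\ }\Cnull_{\geq 2} \]
between $2$-connective, $p$-complete spectral Lie algebras and simply connected Frobenius-null coalgebras. For every $C\in\cC_{\geq2}$, the fiber of $\varphi\colon C\to C$ in $\cC_{\geq 2}$ is the homology of a spectral Lie algebra whose underlying spectrum is $\tau_{\geq2}T_C$. Here $T_C$ is the tangent complex of $C$ at its base point.
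\end{mainthm}

This is a spherical counterpart of the theorem of Milnor and Moore \cite{mm} on restricted Lie algebras in characteristic $p$, and of its simplicial version due to Konovalov \cite{kon}. Behrens and Rezk \cite{br} ask where the Lie algebras of $p$-adic homotopy theory are to be found. Theorem~\ref{thmB} gives one answer. They form the fiber at $0$ of a family whose fiber at $1$ is the category of Frobenius-fixed coalgebras. The dual of the latter is Yuan's model for finite complexes \cite{yuan}, and an extension beyond finite complexes by Nikolaus and Riedel is announced in \cite{nik}. We do not use any result on the fiber at $1$.

We then turn to deformation theory. Riedel \cite{riedel} introduced \emph{formally \'etale} coalgebras, showed that they lift uniquely from $\F_p$ to the sphere, and proved that the homology of a connected space is formally \'etale. This leaves open which other coalgebras are rigid in this sense. Theorem~\ref{thmB} suggests that the obstruction is the Frobenius kernel, and we prove the following.

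\begin{mainthm}\label{thmC}
Let $C\in\cC$ be connected. If $T_C=0$, then the Frobenius of $C$ is an equivalence. This holds in particular if $\bS\oplus C$ is formally \'etale.
\end{mainthm}

Combining this with the characterization theorem of Bachmann--Burklund \cite{bb}, which extends that of Mandell \cite{mandell}, we can recognize spaces by their rigidity.

\begin{maincor}\label{corD}
Let $A$ be a coaugmented, connective, formally \'etale $\F_p$-coalgebra with $\pi_0A=\F_p$, $\pi_1A=0$ and all $\pi_iA$ finite. Then $\overline{\F}_p\otimes A\simeq\overline{\F}_p[X]$ for a simply connected $p$-complete space $X$.
\end{maincor}

The proof of Theorem~\ref{thmA} has three parts. First, we show that $\iota$ has exactly two endomorphisms, $0$ and $\id$. This produces the lift to $\Cnull$ with all of its coherences. Second, we show that the cofree divided power coalgebra on a connected spectrum is also cofree among Frobenius-null coalgebras. The input here is the generalized Segal conjecture of Bergsaker--Rognes and Nikolaus \cite{bergrog,nik}, together with the fixed points of partition complexes, which were determined by Arone--Dwyer--Lesh and Arone--Brantner \cite{adl,ab}. The Barr--Beck theorem then settles the connected case. Third, we remove connectivity by descent along the suspension functor, using a resolution which for spaces goes back to Hopkins \cite{hopkins}.

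We make no claim about unbounded coalgebras, for which \eqref{frob} is not defined. We also do not know whether Theorem~\ref{thmC} holds without connectedness.

\subsection*{Outline}
Section~\ref{sec:coalg} collects what we need about mapping spaces and limits of coalgebras, and defines Frobenius-null coalgebras. Section~\ref{sec:dp} reviews divided powers. In Section~\ref{sec:stable} we compare coalgebras with Frobenius modules in a stable range. Theorem~\ref{thmA} is proved in Section~\ref{sec:main}, and the remaining results in Section~\ref{sec:appl}.

\subsection*{Conventions}
\begin{itemize}
\item[(1)] Category means $\infty$-category. We pass to a larger universe when needed. Mapping spaces are written $\Map$ and mapping spectra $\map$.
\item[(2)] We write $\Sp_p$ for $p$-complete spectra and $\cD\subseteq\Sp_p$ for the bounded below ones. Tensor products and colimits of spectra are $p$-completed.
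\item[(3)] The letter $U$ denotes any forgetful functor to $\cD$. A subscript $\geq n$ denotes the objects with $n$-connective underlying spectrum. \emph{Connected} means $1$-connective and \emph{simply connected} means $2$-connective.
\item[(4)] A map of spectra or spaces is \emph{$j$-connective} if its fibers are. Thus a map of spaces is $0$-connective if it is surjective on $\pi_0$.
\item[(5)] A spectrum $X$ has \emph{dimension $\leq d$} if $\map(X,Y)$ is $(c-d)$-connective for every $c$-connective $Y\in\Sp_p$. Sums of $d$-spheres are examples.
\end{itemize}

\section{Coalgebras}\label{sec:coalg}

In this section we filter the category of coalgebras by arity and use the filtration to control mapping spaces and limits. We then recall the Frobenius and define its vanishing locus.

\subsection{Generalities}

\begin{definition}
For a symmetric monoidal category $\cV$ we put $\cCAlg^{\mathrm{nu}}(\cV)=\mathrm{CAlg}^{\mathrm{nu}}(\cV^\op)^\op$. We write $\cC\subseteq\cCAlg^{\mathrm{nu}}(\Sp_p)$ for the full subcategory of bounded below objects, and call these \emph{coalgebras}.
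\end{definition}

\begin{remark}\label{basics}
We use the following standard facts, see \cite[\S5.4.4]{ha} and \cite[\S3.1]{ellI}.
\begin{enumerate}
\item The functor $C\mapsto\bS\oplus C$ identifies non-counital coalgebras with coaugmented counital ones. For counital $B$ we have $\Map_{\cCAlg}(B,\bS\oplus C)\simeq\Map_\cC(B,C)$.
\item Each $\cC_{\geq n}$ is pointed and presentable, and $U$ is conservative and preserves colimits. The product of $C$ and $D$ is $C\oplus D\oplus(C\otimes D)$.
\item There is a colimit preserving functor $\triv\colon\Sp_p\to\cCAlg^{\mathrm{nu}}(\Sp_p)$ which equips a spectrum with the zero comultiplications.
\end{enumerate}
\end{remark}

\begin{construction}
Let $\Pi_m$ be the nerve of the poset of partitions of $\{1,\dots,m\}$, with the finest and the coarsest partition removed. If $\cV$ has small limits, we set
\[ A_m(X)=(X^{\otimes m})^{h\Sigma_m},\qquad B_m(X)=\bigl((X^{\otimes m})^{\Pi_m}\bigr)^{h\Sigma_m}. \]
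The map $\Pi_m\to *$ induces $A_m\to B_m$. For a functor $G\colon\cV\to\cV$, let $\LEq(G)$ be the category of pairs $(X,\,X\to GX)$. Its mapping spaces are the equalizers of the two maps $\Map(X,Y)\to\Map(X,GY)$, and it has all limits which are preserved by $G$, computed in $\cV$; compare \cite[Proposition II.1.5]{ns}.
\end{construction}

Versions of the next statement appear in \cite{heuts,barkan}.

\begin{proposition}\label{tower}
Let $\cV$ be symmetric monoidal with small limits. Then $\cCAlg^{\mathrm{nu}}(\cV)$ is the limit of a tower of categories $\cC_m(\cV)$ with $\cC_1(\cV)=\cV$ and pullback squares
\[\begin{tikzcd}
\cC_m(\cV)\ar[r]\ar[d] & \LEq(A_m)\ar[d]\\
\cC_{m-1}(\cV)\ar[r] & \LEq(B_m).
\end{tikzcd}\]
The top functor records the $m$-fold comultiplication. The construction is natural in non-unital oplax symmetric monoidal functors.
\end{proposition}

\begin{proof}
Let $W$ be the Boardman--Vogt resolution of the non-unital commutative operad, built from trees whose vertices have at least two inputs. The space $W(m)$ is the cone on the space $\partial W(m)$ of trees having an inner edge of length one, and $\partial W(m)$ is equivariantly equivalent to $\Pi_m$ by \cite{robinson}. Let $W_m\subseteq W$ be the suboperad generated in arities $\leq m$. Then $W_1$ is trivial, $W=\bigcup_m W_m$, and $W_m$ is the pushout of $W_{m-1}$ along the map of free operads induced by $\partial W(m)\to W(m)$. Trees with labelled leaves have no automorphisms, so such pushouts are invariant under aritywise weak equivalences. They are therefore pushouts of $\infty$-operads.

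Put $\cC_m(\cV)=\mathrm{Alg}_{W_m}(\cV^\op)^\op$. Passing to algebras turns colimits of $\infty$-operads into limits of categories. A coalgebra over the free operad on a $\Sigma_m$-space $K$ in arity $m$ is an object $X$ with a map to $((X^{\otimes m})^K)^{h\Sigma_m}$. This gives the squares.
\end{proof}

\begin{lemma}\label{compare}
Let $G\colon\cV\to\cV'$ be a non-unital oplax symmetric monoidal functor between categories with small limits. Let $C,D$ be coalgebras in $\cV$ and let $C'\to GC$ be a map of coalgebras in $\cV'$. Suppose that
\[ \Map_\cV(C,D^{\otimes m})\to\Map_{\cV'}(C',(GD)^{\otimes m}) \]
is an equivalence for all $m\geq1$. Then the map $\Map(C,D)\to\Map(C',GD)$ on spaces of coalgebra maps is an equivalence.
\end{lemma}

\begin{proof}
By Proposition~\ref{tower}, the mapping space in $\cC_m(\cV)$ is obtained by limits from the one in $\cC_{m-1}(\cV)$, the space $\Map_\cV(C,D)$ and the $\Sigma_m$-space $\Map_\cV(C,D^{\otimes m})$. The same holds in $\cV'$, compatibly with the given map. Induct on $m$ and pass to the limit.
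\end{proof}

\begin{lemma}\label{limits}
Consider a diagram in $\cC$ whose limit in $\Sp_p$ is bounded below and is preserved by $X\mapsto X^{\otimes m}$ for all $m\geq1$. Then the diagram has a limit in $\cC$, and $U$ preserves it.
\end{lemma}

\begin{proof}
The functors $A_m$ and $B_m$ preserve the limit. So it exists in $\LEq(A_m)$ and $\LEq(B_m)$ and is computed on underlying spectra. Now apply Proposition~\ref{tower}.
\end{proof}

\subsection{Descent along the suspension}

\begin{construction}
For an object $X$ of a pointed category with finite colimits, let $X\to J^\bullet X$ be the \v Cech conerve of $X\to0$. Then $J^sX$ is a coproduct of $s$ copies of $\Sigma X$. We call a cosimplicial object of $\cD$ \emph{tame} if it is split or is equivalent to $J^\bullet X$ for some $X\in\cD$.
\end{construction}

\begin{lemma}\label{join}\leavevmode
\begin{enumerate}
\item If $G$ is an $r$-excisive functor from $\cD$ to a stable category, then $GX\to\Tot_sG(J^\bullet X)$ is an equivalence for all $s\geq r$.
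\item If a functor $G$ from $\cD_{\geq1}$ to spaces preserves finite products, then
\[ \Tot G(J^\bullet X)\xrightarrow{\ \sim\ }\Tot_1G(J^\bullet X)=\Omega G(\Sigma X). \]
\end{enumerate}
\end{lemma}

\begin{proof}
The object $\Tot_s$ is a limit over the non-empty subsets of $[s]$ by \cite[Lemma 1.2.4.17]{ha}. The $(s+1)$-cube obtained by restricting $X\to J^\bullet X$ is strongly cocartesian. This proves (1).

Taking $G=\id$ in (1), the Tot-tower of $J^\bullet X$ is $0\leftarrow X=X=\cdots$. The cotensor of $\Sigma X$ with the pointed simplicial circle $S^1_\bullet$ has the same tower, so the two cosimplicial spectra are equivalent by \cite[Theorem 1.2.4.1]{ha}. A functor preserving finite products commutes with cotensors by finite pointed sets. Hence $G(J^\bullet X)\simeq\Map_*(S^1_\bullet,G(\Sigma X))$, which gives (2).
\end{proof}

\begin{corollary}\label{tameC}
A cosimplicial object of $\cC$ with tame underlying object has a totalization, and $U$ preserves it. In particular $C\simeq\Tot J^\bullet C$ for every $C\in\cC$.
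\end{corollary}

\begin{proof}
Split totalizations are preserved by all functors, and $X\mapsto X^{\otimes m}$ is $m$-excisive. So Lemma~\ref{limits} applies.
\end{proof}

\subsection{The Frobenius}

For $X\in\cD$ the Tate diagonal $X\to(X^{\otimes p})^{tC_p}$ is an equivalence \cite[Theorem III.1.7]{ns}. So \eqref{frob} defines a natural endomorphism of the functor $U\colon\cC\to\cD$.

\begin{definition}
Let $\cF=\Fun(B\N,\cD)$ be the category of \emph{Frobenius modules}, that is, of bounded below spectra with an endomorphism $\varphi$. The map \eqref{frob} defines a functor $\cC\to\cF$, which we leave out of the notation.
\end{definition}

We use two theorems from \cite{nik}. The first is Theorem 1.2 there, in the form given in Proposition 2.1. For spectra of finite type it is due to Bergsaker--Rognes \cite{bergrog}. The second is Theorem 1.3 there.

\begin{theorem}[Bergsaker--Rognes, Nikolaus]\label{segal}
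Let $H$ be a finite $p$-group and $X$ a bounded below spectrum. The map from the norm $N_e^HX$ to its Borel completion is an equivalence of genuine $H$-spectra modulo $p$.
\end{theorem}

\begin{theorem}[Nikolaus]\label{action}
The monoidal category $B\N$ acts on the category of counital, bounded below, $p$-complete coalgebras. Its object acts as the identity functor, and $1\in\N$ acts by a natural transformation refining \eqref{frob}.
\end{theorem}

\begin{construction}
The action passes to coaugmented coalgebras, and so to $\cC$ and to each $\cC_{\geq n}$. Let $\cA$ be the category of presheaves of pointed spaces on $B\N$, with the Day convolution. Its unit is $\N_+$. Since $\cC_{\geq n}$ is pointed and presentable, the action extends uniquely to an action of $\cA$ which preserves colimits in each variable. These actions are compatible as $n$ varies.

The cofiber $Z=\cofib(\varphi\colon\N_+\to\N_+)$ is the pointed set $\{0,1\}$, on which $\varphi$ acts as zero. It is a quotient monoid of $\N_+$, and hence an algebra in $\cA$. For $C\in\cC$ we have
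\[ Z\otimes C\simeq\cofib(\varphi\colon C\to C)=:C/\varphi. \]
\end{construction}

\begin{definition}
The category of \emph{Frobenius-null coalgebras} is $\Cnull=\mathrm{LMod}_Z(\cC)$.
\end{definition}

\begin{remark}\label{modules}
A $Z$-module structure on $C$ begins with a retraction of $C\to C/\varphi$, which is a nullhomotopy of $\varphi$, and continues with the usual coherences. By \cite[\S4.2.3]{ha}, the forgetful functor $\Cnull\to\cC$ creates limits and uniformly bounded below colimits. So Corollary~\ref{tameC} holds for $\Cnull$ as well. The forgetful functor has the left adjoint $C\mapsto C/\varphi$, and every object of $\Cnull_{\geq n}$ is a geometric realization of objects $C/\varphi$ with $C\in\cC_{\geq n}$.
\end{remark}

\section{Review of divided powers}\label{sec:dp}

We recall the definition of divided power coalgebras, following Heuts \cite{heuts}, and verify the two formal properties that we need.

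\begin{construction}\label{dp}
The non-unital commutative cooperad makes
\[ \Sym(X)=\bigoplus_{m\geq1}(X^{\otimes m})_{h\Sigma_m} \]
into a comonad on $\Sp_p$. Its coalgebras are the conilpotent divided power coalgebras of \cite{fg}. To drop conilpotence, write $\Sym^{\leq r}$ for the quotient given by the first $r$ summands, and let $c\colon\Sp_p\to\mathrm{Pro}(\Sp_p)$ be the inclusion. There is a comonad $\hSym$ on $\mathrm{Pro}(\Sp_p)$ which preserves cofiltered limits and sends $cX$ to the pro-object $\{\Sym^{\leq r}X\}_r$. We write $\Cdp$ for the category of $\hSym$-coalgebras whose underlying object is $cX$ with $X\in\cD$.

The map $c\Sym\to\hSym\,c$ lets us regard a bounded below $\Sym$-coalgebra as an object of $\Cdp$. Furthermore there is a functor $\iota\colon\Cdp\to\cC$ over $\cD$. The $m$-fold comultiplication of $\iota P$ is the natural composite
\[ P\longrightarrow(P^{\otimes m})_{h\Sigma_m}\xrightarrow{\ \mathrm{Nm}\ }(P^{\otimes m})^{h\Sigma_m}. \]
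Colimits in $\Cdp_{\geq n}$ are computed on underlying spectra, so $\iota$ preserves them.
\end{construction}

\begin{lemma}\label{tameP}
A cosimplicial object of $\Cdp$ with tame underlying object has a totalization, and $U$ preserves it.
\end{lemma}

\begin{proof}
A limit which is preserved by all powers of a comonad lifts to its coalgebras. So it suffices to see that $\hSym{}^s\,c$ preserves the underlying totalization for every $s\geq0$. This is clear in the split case. Otherwise, note that $\hSym{}^s\,c$ is a cofiltered limit of functors $cG$, where $G$ is a composite of $s$ functors of the form $\Sym^{\leq r}$. Each $cG$ is excisive of some finite degree, so Lemma~\ref{join}(1) applies.
\end{proof}

For $M\in\cD_{\geq1}$, let $\Cof(M)\in\Cdp_{\geq1}$ be the image of the cofree $\Sym$-coalgebra on $M$.

\begin{lemma}\label{cofree}
The functor $U\colon\Cdp_{\geq1}\to\cD_{\geq1}$ is comonadic, with right adjoint $\Cof$. The counit is the projection $\Sym(M)\to M$.
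\end{lemma}

\begin{proof}
Consider the map $u\colon c\Sym(M)\to\hSym(cM)$ of $\hSym$-coalgebras. For $G$ as in the previous proof, the map $G(\Sym M)\to G(\Sym^{\leq r}M)$ is $r$-connective, so that $G(\Sym M)\simeq\lim_rG(\Sym^{\leq r}M)$. Hence $\Map(cX,\hSym{}^s(u))$ is an equivalence for all $X$ and $s$. Mapping spaces of coalgebras over a comonad are totalizations of such spaces. Thus, for $P\in\Cdp$,
\[ \Map(P,\Cof M)\simeq\Map_{\hSym}(P,\hSym(cM))\simeq\Map(UP,M). \]
Comonadicity follows from the split case of Lemma~\ref{tameP} and the Barr--Beck theorem \cite[Theorem 4.7.3.5]{ha}.
\end{proof}

\begin{remark}\label{shuffle}
The coalgebra $S(M):=\iota\Cof(M)$ is $\Sym(M)$ with its usual comultiplication, whose components are the transfers for $\Sigma_a\times\Sigma_b\subseteq\Sigma_{a+b}$. The map $S(M\oplus M')\to S(M)\times S(M')$ is therefore the standard equivalence
\[ \Sym(M\oplus M')\simeq\Sym(M)\oplus\Sym(M')\oplus(\Sym(M)\otimes\Sym(M')). \]
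So $S\colon\cD_{\geq1}\to\cC$ preserves finite products.
\end{remark}

\section{The stable range}\label{sec:stable}

The functor $(X^{\otimes m})^{h\Sigma_m}$ does not raise connectivity, so a priori every arity could contribute to a highly connected coalgebra. We show that in a stable range all contributions cancel except for the Frobenius.

\subsection{Fixed points of partition complexes}

Write $K_m=\cofib((\Pi_m)_+\to S^0)$ for the unreduced suspension of $\Pi_m$. This is a finite pointed $\Sigma_m$-complex of dimension $m-2$. The homotopy types in the next lemma are known \cite{adl,ab}. We give the argument because we need the action of the Weyl group.

\begin{lemma}\label{fixed}
Let $H\subseteq\Sigma_m$ be a non-trivial $p$-subgroup.
\begin{enumerate}
\item The space $K_m^H$ is contractible unless $H$ is elementary abelian and acts freely.
\item If $H$ is elementary abelian of rank $k$ and acts freely with $i$ orbits, then $K_m^H$ is equivalent to a finite wedge of spheres of dimension $k+i-2$.
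\item In case (2), let $W_0$ be the subgroup of the Weyl group of $H$ which preserves each orbit. If $k\geq2$, then $H_*(W_0;\widetilde H^*(K_m^H;\F_p))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $H$ acts transitively, with a stabilizer $H'$. Then $\Pi_m^H$ is the poset of subgroups $H'\subsetneq L\subsetneq H$. Let $\mathrm{Fr}$ be the Frattini subgroup of $H$. If $\mathrm{Fr}\not\subseteq H'$, the inclusions $L\subseteq L\cdot\mathrm{Fr}\supseteq H'\cdot\mathrm{Fr}$ contract this poset. Otherwise $H'$ is normal, and so it is trivial because the action is faithful. Then $H$ is elementary abelian and $\Pi_m^H$ is its Tits building. This is a wedge of $(k-2)$-spheres whose homology is the Steinberg module $\mathrm{St}$ of $W_0=\mathrm{GL}(H)$. Over $\F_p$, the module $\mathrm{St}$ is projective and irreducible of dimension $p^{k(k-1)/2}$. For $k\geq2$ neither it nor its dual has any group homology.

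Now suppose that $H$ has a set $I$ of $i\geq2$ orbits. The orbit partition $x$ lies in the proper part of the lattice of invariant partitions. By a theorem of Bj\"orner--Walker \cite{bw}, removing the complements of $x$ from $\Pi_m^H$ leaves a contractible poset. A complement $y$ is a quotient of the $H$-set $\{1,\dots,m\}$ onto which each orbit maps bijectively. All complements have the same number of blocks, so they form an antichain. Collapsing the contractible subcomplex gives a homotopy equivalence
\[ \Pi_m^H\longrightarrow\bigvee_y\Sigma\bigl((\Pi_m^H)_{<y}*(\Pi_m^H)_{>y}\bigr), \]
which is equivariant for the Weyl group. An invariant refinement of $y$ is determined by its restriction to one block, so $(\Pi_m^H)_{<y}\cong\Pi_i$. This is a wedge of $(i-3)$-spheres. The poset $(\Pi_m^H)_{>y}$ is the fixed partition poset of the faithful, transitive $H$-set of blocks of $y$. Hence (1) and (2) follow from the transitive case.

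For (3), identify $\{1,\dots,m\}$ with $H\times I$. Then $W_0=(H^I/H)\rtimes\mathrm{GL}(H)$, and it permutes the complements transitively. The complement with blocks $\{h\}\times I$ has stabilizer $\mathrm{GL}(H)$, which acts trivially on $\Pi_i$. So $\widetilde H^*(K_m^H;\F_p)$ is induced from a sum of copies of the dual of $\mathrm{St}$, and Shapiro's lemma finishes the proof.
\end{proof}

\subsection{Coalgebras and Frobenius modules}

\begin{construction}\label{layers}
Put $B'_m=B_m$ for $m\neq p$, and $B'_p(X)=B_p(X)\times(X^{\otimes p})^{tC_p}$. There is an evident map $A_m\to B'_m$, and we write $L_m$ for its fiber.

For $m\geq p$, let $\cE_m$ be the category of bounded below objects of $\cC_m(\Sp_p)$. For $m<p$, let $\cE_m$ be the category of such objects $X$ together with a map $X\to(X^{\otimes p})^{tC_p}\simeq X$. The functor $\cE_p\to\cE_{p-1}$ remembers the Frobenius. Then $\cE_1=\cF$ and $\lim_m\cE_m=\cC$. By Proposition~\ref{tower}, the functor $\cE_m\to\cE_{m-1}$ is a pullback of $\LEq(A_m)\to\LEq(B'_m)$.
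\end{construction}

\begin{proposition}\label{key}
Let $n\geq1$ and let $f\colon X\to X'$ be a $j$-connective map in $\cD_{\geq n}$. Then $L_m(f)$ is $(j+n-1)$-connective for all $m\geq2$. In particular $L_m(X)$ is $(2n-1)$-connective.
\end{proposition}

\begin{proof}
The second claim is the case $X'=0$ of the first. The connectivity of a $p$-complete spectrum can be tested modulo $p$, so we work modulo $p$ in ordinary spectra. Put $G=\Sigma_m$ and
\[ \widetilde L_m(X)=\fib(A_mX\to B_mX)=\map(K_m,X^{\otimes m})^{hG}. \]

Let $X^{\wedge m}$ be the genuine $G$-spectrum given by the indexed smash product \cite{hhr}. If $H\subseteq G$ acts freely with set of orbits $I$, then $X^{\wedge m}$ restricts to $N_e^H(X^{\otimes I})$. The diagonal identifies $\Phi^HX^{\wedge m}$ with $X^{\otimes I}$, and the Weyl group $W(H)$ acts through its permutation action on $I$. Let $\mathbb D$ denote the dual of a finite pointed complex. Put $Y=\mathbb D(K_m)\otimes X^{\wedge m}/p$ and let $bY$ be its Borel completion. Then $(bY)^G=\widetilde L_m(X)/p$.

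\emph{Step 1.} Let $\mathcal P$ be the family of $p$-subgroups of $G$. We claim that $E\mathcal P_+\otimes Y\to bY$ is an equivalence, and we check this on geometric fixed points.

Suppose that $H$ is not a $p$-group. Then $\Phi^H$ kills the source. If $P$ is a Sylow $p$-subgroup, the Burnside class $[G/P]$ acts invertibly on $bY$, since it does so on the underlying spectrum. It acts as zero on $\Phi^H$. Hence $\Phi^H$ kills the target as well.

Suppose that $H$ is a $p$-group. Since $K_m$ is finite, the map in question is the tensor product of $\mathbb D(K_m^H)$ with
\[ \Phi^H(X^{\wedge m}/p)\longrightarrow\Phi^Hb(X^{\wedge m}/p). \]
If $H$ does not act freely, then $\mathbb D(K_m^H)=0$ by Lemma~\ref{fixed}. If it acts freely, the displayed map is an equivalence by Theorem~\ref{segal}.

\emph{Step 2.} By isotropy separation, $(E\mathcal P_+\otimes Y)^G$ has a natural finite filtration with quotients $(\Phi^HY)_{hW(H)}$, one for each conjugacy class of $p$-subgroups. By Step 1 and Lemma~\ref{fixed}(1), this is a filtration of $\widetilde L_m(X)/p$ with quotients
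\[ Q_k(X)=\bigl(\mathbb D(K_m^H)\otimes X^{\otimes m/p^k}/p\bigr)_{hW(H)}. \]
Here $k\geq0$ runs through the integers with $p^k\mid m$, and $H$ is elementary abelian of rank $k$ and acts freely. The bottom term $Q_0$ maps to $\widetilde L_m(X)/p$ by the norm.

\emph{Step 3.} For $k\geq2$, the normal subgroup $W_0\subseteq W(H)$ acts trivially on $X^{\otimes m/p^k}$. By Lemma~\ref{fixed}(3), the homotopy orbits under $W_0$ have vanishing $\F_p$-homology. They are bounded below and $p$-power torsion, so they vanish. Hence $Q_k=0$.

The map $f^{\otimes i}$ is $(j+(i-1)n)$-connective. Since $K_m$ has dimension $m-2$, the connectivity of $Q_0(f)$ is at least
\[ j+(m-1)n-(m-2)\geq j+n. \]
If $m=pi$ with $i\geq2$, then Lemma~\ref{fixed}(2) shows that the connectivity of $Q_1(f)$ is at least
\[ j+(i-1)n-(i-1)\geq j+n-1. \]
This proves the proposition for $m\neq p$, where $L_m=\widetilde L_m$.

\emph{Step 4.} For $m=p$ we have $L_p(X)=\fib(\widetilde L_p(X)\to(X^{\otimes p})^{tC_p})$. It remains to show that $Q_1(X)=(bY)^{tG}\to(X^{\otimes p})^{tC_p}/p$ is an equivalence, for then $L_p(X)/p\simeq Q_0(X)$. The group $C_p$ acts freely on the finite complex $\Pi_p$, so the target is $(bY)^{tC_p}$. By Step 1, this is $\Phi^{C_p}Y\simeq X/p$. The map is restriction from $\Sigma_p$ to $C_p$, which is the transfer $(X/p)_{hW(C_p)}\to X/p$. This is an equivalence, because $W(C_p)=\F_p^\times$ has order prime to $p$ and acts trivially.
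\end{proof}

\begin{corollary}\label{range}
Let $n\geq1$.
\begin{enumerate}
\item Every object of $\cF_{\geq n}$ of dimension $\leq2n-1$ lifts to $\cC$.
\item Let $f\colon D\to D'$ be a $j$-connective map in $\cC_{\geq n}$, and let $P\in\cC$ have dimension $\leq d$. Then
\[ \Map_\cC(P,D)\longrightarrow\Map_\cF(P,D)\times_{\Map_\cF(P,D')}\Map_\cC(P,D') \]
is $(j+n-2-d)$-connective. In particular, $\Map_\cC(P,D)\to\Map_\cF(P,D)$ is $(2n-2-d)$-connective.
\end{enumerate}
\end{corollary}

\begin{proof}
The obstruction to lifting $X\in\cE_{m-1}$ to $\cE_m$ is the composite $X\to B'_mX\to\Sigma L_mX$. In the situation of (1) its target is $2n$-connective, so it vanishes.

For (2), a map $P\to D$ in $\cE_{m-1}$ gives two lifts of the same map $P\to B'_mD$ to $A_mD$. Taking their difference, we get a fiber sequence
\[ \Map_{\cE_m}(P,D)\longrightarrow\Map_{\cE_{m-1}}(P,D)\longrightarrow\Map(P,L_mD), \]
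which is natural in $D\in\cC$. So the analogue of the map in (2) for the functor $\cE_m\to\cE_{m-1}$ is a base change of $*\to\Map(P,\fib L_m(f))$. By Proposition~\ref{key} it is $(j+n-2-d)$-connective. The map in (2) is the composite of a tower of base changes of these maps. Finally, a map of spaces is $r$-connective if and only if it has the lifting property against $S^{i-1}\to*$ for $0\leq i\leq r$, and this condition passes to composites of towers.
\end{proof}

\begin{corollary}\label{cells}
Every $C\in\cC_{\geq2}$ is a sequential colimit of simply connected coalgebras of finite dimension.
\end{corollary}

\begin{proof}
We construct $0=C^{(1)}\to C^{(2)}\to\cdots\to C$ in $\cC_{\geq2}$ such that $C^{(j)}$ has dimension $\leq j$ and the fiber $F_j\in\cF$ of $C^{(j)}\to C$ is $j$-connective. Given $C^{(j)}$, choose a map $P\to F_j$ in $\cF$ which is onto on $\pi_j$, where $P$ is the free Frobenius module on a sum of $j$-spheres. By Corollary~\ref{range}(1) we may lift $P$ to $\cC$. Now apply Corollary~\ref{range}(2) with $n=2$ and $d=j$. It lifts the map $P\to C^{(j)}$ to $\cC$, together with the nullhomotopy of its composite to $C$. Let $C^{(j+1)}$ be the cofiber of this map. Then $F_{j+1}=\cofib(P\to F_j)$ is $(j+1)$-connective.
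\end{proof}

\section{Frobenius-null coalgebras}\label{sec:main}

We now prove Theorem~\ref{thmA}. We first construct the functor $\Cdp\to\Cnull$, then compare cofree objects, and finally descend from the connected case.

\subsection{The canonical nullhomotopy}

Write $\nat$ for the spectrum of natural transformations between functors with values in $\Sp_p$.

\begin{lemma}\label{nat}
Consider $U$ as a functor on $\Cdp_{\geq1}$. For $m\geq1$, the $m$-fold comultiplication defines an equivalence $\bS\to\nat(U,U^{\otimes m})$.
\end{lemma}

\begin{proof}
The adjunction of Lemma~\ref{cofree} gives
\[ \nat(U,U^{\otimes m})\simeq\nat(\Sym X,X^{\otimes m})\simeq\prod_{a\geq1}\nat(X^{\otimes a},X^{\otimes m})^{h\Sigma_a}, \]
where the variable $X$ ranges over $\cD_{\geq1}$. In this additive category the direct sum is both left and right adjoint to the diagonal. Therefore
\[ \nat(X^{\otimes a},X^{\otimes m})\simeq\bigoplus_{g\colon\{1,\dots,m\}\to\{1,\dots,a\}}\nat\bigl(X_1\otimes\cdots\otimes X_a,\;X_{g(1)}\otimes\cdots\otimes X_{g(m)}\bigr). \]
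Since $\cD_{\geq1}$ has a zero object, there are no maps in either direction between a functor which is constant in some variable and a functor which vanishes when that variable is zero. So the summand indexed by $g$ vanishes if $g$ is not surjective.

Suppose that $g$ takes the value $i$ at least twice. Use the adjunction once more to replace two occurrences of $X_i$ in the target by independent variables $X'$ and $X''$, and $X_i$ in the source by $X'\oplus X''$. The source now splits into two summands, each constant in one of these variables. So this term vanishes as well.

If $g$ is a bijection, the term is $\bS$, because a colimit preserving functor $\cD_{\geq1}\to\Sp_p$ is determined by its value on $\Sigma\bS$. Altogether $\nat(U,U^{\otimes m})\simeq\bS[\Sigma_m]^{h\Sigma_m}\simeq\bS$. The generator is the projection to $(X^{\otimes m})_{h\Sigma_m}$ followed by the norm. By Construction~\ref{dp}, it corresponds to the comultiplication.
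\end{proof}

\begin{proposition}\label{endo}
The space of endomorphisms of $\iota\colon\Cdp\to\cC$ is the discrete space $\{0,\id\}$.
\end{proposition}

\begin{proof}
Write $\iota_n$ for the restriction of $\iota$ to $\Cdp_{\geq n}$. We regard $\iota_1$ as a coalgebra structure on the object $U$ of $\cV'=\Fun(\Cdp_{\geq1},\Sp_p)$. It makes the functor $\Sp_p\to\cV'$, $X\mapsto X\otimes U$, non-unital oplax symmetric monoidal. This functor sends the coalgebra $\bS$, whose comultiplication is the canonical equivalence, to $\iota_1$. By Lemmas~\ref{compare} and~\ref{nat}, followed by duality,
\[ \End(\iota_1)\simeq\Map_\cC(\bS,\bS)\simeq\Map_{\mathrm{CAlg}(\Sp_p)}(\bS\times\bS,\bS). \]
Since $\bS\times\bS$ is \'etale, the last space is the set of idempotents of $\mathbb Z_p$. So $\End(\iota_1)=\{0,\id\}$.

By Corollary~\ref{tameC} we have $\iota_n\simeq\Tot\iota_{n+1}J^\bullet$, naturally in endomorphisms of $\iota_n$. So $\End(\iota_n)$ is a retract of $\End(\iota_{n+1})$. It contains the two distinct points $0$ and $\id$, so downward induction gives $\End(\iota_n)=\{0,\id\}$ for all $n\leq1$. Finally, $\End(\iota)=\lim_n\End(\iota_n)$.
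\end{proof}

\begin{corollary}\label{lift}
The space of lifts of $\iota$ to a functor $\bar\iota\colon\Cdp\to\Cnull$ is contractible.
\end{corollary}

\begin{proof}
Such a lift is a $Z$-module structure on the object $\iota$ of $\Fun(\Cdp,\cC)$, on which $\cA$ acts pointwise. By \cite[\S4.7.1]{ha}, this is the same as a map of algebras $Z\to E$ in $\cA$, where $E$ is the endomorphism object of $\iota$. The underlying pointed space of $E$ is $\End(\iota)=\{0,\id\}$. The $p$-fold comultiplication of $\iota P$ factors through the norm, so the Frobenius of $\iota P$ is null on underlying spectra. Thus $\varphi$ acts on $E$ as zero. As $E$ is discrete, algebra maps into it are computed in pointed $\N$-sets, and there is exactly one map from $Z$.
\end{proof}

\subsection{Cofree objects}

Recall that $S(M)=\iota\Cof(M)$.

\begin{lemma}\label{deloop}
For $M\in\cD_{\geq1}$ and $C\in\cC$, the natural map $\Map_\cC(C,S(M))\to\Omega\Map_\cC(C,S(\Sigma M))$ is an equivalence.
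\end{lemma}

\begin{proof}
On $\cD_{\geq1}$, the connectivities of the summands of $\Sym(X)^{\otimes m}$ tend to infinity. So this functor is the product of its summands, each of which is excisive of finite degree. By Lemma~\ref{join}(1) and Lemma~\ref{limits} we get $S(M)\simeq\Tot S(J^\bullet M)$ in $\cC$. The functor $\Map_\cC(C,S(-))$ preserves finite products by Remark~\ref{shuffle}, so Lemma~\ref{join}(2) gives the claim.
\end{proof}

\begin{proposition}\label{universal}
For $N\in\Cnull$ and $M\in\cD_{\geq1}$, the projection $\Sym(M)\to M$ induces an equivalence
\[ \Map_{\Cnull}(N,\bar\iota\Cof M)\longrightarrow\Map_\cD(UN,M). \]
\end{proposition}

\begin{proof}
By Remark~\ref{modules} we may assume that $N=C/\varphi$. Write $(M,0)\in\cF$ for $M$ with the zero endomorphism. The map then takes the form
\[ \theta_{C,M}\colon\Map_\cC(C,S(M))\longrightarrow\Map_\cD(C/\varphi,M)\simeq\Map_\cF(C,(M,0)), \]
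and it is natural in $C$ and $M$. By the Yoneda lemma it is induced by a map $S(M)\to(M,0)$ in $\cF$. Restricting along $C\to C/\varphi$ shows that the underlying map of spectra is the projection.

Both sides turn colimits in $C$ into limits. By Lemma~\ref{deloop}, we therefore have
\begin{equation}\label{shift}
\theta_{C,M}\simeq\Omega^k\theta_{C,\Sigma^kM}\simeq\theta_{\Sigma^kC,\Sigma^kM}
\end{equation}
for all $k\geq0$. Suppose first that $C$ has dimension $\leq d$. The right hand map in \eqref{shift} factors as
\[ \Map_\cC(\Sigma^kC,S(\Sigma^kM))\to\Map_\cF(\Sigma^kC,S(\Sigma^kM))\to\Map_\cF(\Sigma^kC,(\Sigma^kM,0)). \]
The first arrow is $(k-d)$-connective, by Corollary~\ref{range}(2) with $n=k+1$. The projection $\Sym(\Sigma^kM)\to\Sigma^kM$ is $(2k+2)$-connective. A mapping spectrum in $\cF$ is the fiber of an endomorphism of the underlying mapping spectrum, so the second arrow is $(k-d+1)$-connective. Since $k$ is arbitrary, $\theta_{C,M}$ is an equivalence.

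By Corollary~\ref{cells}, the same holds for all $C\in\cC_{\geq2}$. By \eqref{shift}, it then holds for all $C\in\cC$.
\end{proof}

\subsection{The equivalence}

\begin{theorem}\label{main}
The functor $\bar\iota\colon\Cdp\to\Cnull$ is an equivalence.
\end{theorem}

\begin{proof}
We show by downward induction on $n\leq1$ that $\bar\iota$ is an equivalence on $n$-connective objects.

Let $n=1$. The functor $U\colon\Cnull_{\geq1}\to\cD_{\geq1}$ is conservative. It has the right adjoint $\bar\iota\Cof$ by Proposition~\ref{universal}, and it creates split totalizations by Remark~\ref{modules}. So it is comonadic. By Lemma~\ref{cofree}, the functor $\bar\iota$ is then a functor between comonadic categories over $\cD_{\geq1}$ which preserves cofree objects. It is an equivalence by the dual of \cite[Corollary 4.7.3.16]{ha}.

Assume the claim for $n+1$. The functor $\bar\iota$ preserves finite colimits, so it commutes with $J^\bullet$. Moreover, $J^\bullet$ raises connectivity by one. For $P,P'\in\Cdp_{\geq n}$ consider
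\[ \Map(P,P')\longrightarrow\Map_{\Fun(\Delta,\Cdp)}(J^\bullet P,J^\bullet P')\longrightarrow\Map(P,\Tot J^\bullet P'), \]
where the second map is restriction along $P\to J^\bullet P$. The composite is an equivalence by Lemma~\ref{tameP}. The same is true in $\Cnull$, compatibly with $\bar\iota$. So the map induced by $\bar\iota$ on the left hand term is a retract of the map induced on the middle term, and the latter is an equivalence by induction. Thus $\bar\iota$ is fully faithful on $n$-connective objects.

Now let $N\in\Cnull_{\geq n}$. By induction $J^\bullet N\simeq\bar\iota P^\bullet$ for a cosimplicial object $P^\bullet$ of $\Cdp_{\geq n+1}$. Its underlying object is $J^\bullet UN$, which is tame. So $P=\Tot P^\bullet$ exists and has underlying spectrum $UN$. The canonical map $\bar\iota P\to\Tot J^\bullet N\simeq N$ is an equivalence on underlying spectra, and hence an equivalence.
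\end{proof}

Theorem~\ref{thmA} follows from Corollary~\ref{lift}, Theorem~\ref{main} and Remark~\ref{modules}.

\begin{remark}
We used nothing about the action of Theorem~\ref{action} beyond its existence and its underlying map \eqref{frob}. So any two such actions have equivalent fibers at $\varphi=0$.
\end{remark}

\begin{example}
For $C\in\cC$ and $P\in\Cdp$ we obtain
\[ \Map_\cC(C,\iota P)\simeq\Map_{\Cdp}(C/\varphi,P). \]
So the divided power envelope of $C$ is as connective as $C$, and it is dualizable if $C$ is. It vanishes if and only if the Frobenius of $C$ is invertible. For instance, the space of coalgebra maps from the suspension spectrum of a space to $\iota P$ is always contractible.
\end{example}

\section{Lie algebras and deformation theory}\label{sec:appl}

In this section we deduce the remaining statements of the introduction.

\subsection{The Frobenius kernel}

Let $\Lie$ be the category of algebras in $\Sp_p$ over the spectral Lie operad, whose Koszul dual is the commutative cooperad. Chevalley--Eilenberg homology lands in divided power coalgebras, and $\iota\CE$ sends the free Lie algebra on $X$ to $\triv(X)$. We use the theorem of Ching--Harper \cite{ch}, according to which $\CE$ is an equivalence from $\Lie_{\geq2}$ to the $2$-connective $\Sym$-coalgebras. See \cite{heuts} for Koszul duality in a general stable category such as $\Sp_p$. By Lemma~\ref{cofree}, the category of $2$-connective $\Sym$-coalgebras is $\Cdp_{\geq2}$.

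\begin{definition}
The \emph{tangent complex} $T_C\in\Sp_p$ of a coalgebra $C$ is the value on $C$ of the right adjoint of $\triv$. Thus $\Map(X,T_C)\simeq\Map_\cC(\triv X,C)$ for $X\in\cD$.
\end{definition}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The equivalence $\Lie_{\geq2}\simeq\Cnull_{\geq2}$ is the composite of Koszul duality with that of Theorem~\ref{main}. The functor $\iota\CE\colon\Lie_{\geq2}\to\cC_{\geq2}$ preserves colimits, so it has a right adjoint $C\mapsto\mathfrak t_C$. By the equivalence just proved, it also has a left adjoint, and the resulting monad is $B\mapsto B/\varphi$. Hence, for $B\in\cC_{\geq2}$,
\[ \Map_\cC(B,\iota\CE\mathfrak t_C)\simeq\Map_\cC(B/\varphi,C)\simeq\Map_\cC(B,\fib(\varphi_C)). \]
The last step uses the naturality of $\varphi$, and the fiber is formed in $\cC_{\geq2}$. So $\fib(\varphi_C)\simeq\iota\CE\mathfrak t_C$. Mapping out of the free Lie algebra on $X\in\cD_{\geq2}$ gives
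\[ \Map(X,\mathfrak t_C)\simeq\Map_\cC(\triv X,C)\simeq\Map(X,T_C). \]
Therefore the underlying spectrum of $\mathfrak t_C$ is $\tau_{\geq2}T_C$.
\end{proof}

\subsection{Formally \'etale coalgebras}

Let $R$ be a connective $\E_\infty$-ring and $A$ a counital coalgebra in connective $p$-complete $R$-modules. Following \cite{riedel}, we call $A$ \emph{formally \'etale} if the base change map
\[ \Map_{\cCAlg(R\oplus M)}\bigl((R\oplus M)\otimes_RB,\,(R\oplus M)\otimes_RA\bigr)\longrightarrow\Map_{\cCAlg(R)}(B,A) \]
is an equivalence for all connective counital coalgebras $B$ and all connective modules $M$. Here $R\oplus M$ is the split square zero extension.

\begin{lemma}\label{tangent}
Let $C\in\cC_{\geq0}$. If $\bS\oplus C$ is formally \'etale, then $T_C=0$.
\end{lemma}

\begin{proof}
Let $R'$ be a dualizable commutative algebra in $\Sp_p$. The $R'$-linear dual of the multiplication $R'\otimes R'\to R'$ is a map of $R'$-coalgebras $R'\to R'\otimes R'^\vee$. Apply Lemma~\ref{compare} to this map and the functor $R'\otimes-$. Its hypothesis holds by dualizability, so we get
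\[ \Map_\cC(R'^\vee,C)\simeq\Map_{\cCAlg(R')}\bigl(R',R'\otimes(\bS\oplus C)\bigr), \]
naturally in $R'$. Now take $R'=\bS\oplus\Sigma^i\bS$ with $i\geq0$, whose dual is $\bS\oplus\triv(\Sigma^{-i}\bS)$. The case $B=\bS$ of the definition says that $\Map_\cC(R'^\vee,C)\to\Map_\cC(\bS,C)$ is an equivalence. The fiber over zero is $\Map_\cC(\triv(\Sigma^{-i}\bS),C)=\Omega^\infty\Sigma^iT_C$. So this space is contractible for all $i\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
By Lemma~\ref{tangent} it suffices to treat the case $T_C=0$. The Frobenius $\varphi_C\colon C\to C$ is a map of coalgebras by Theorem~\ref{action}. Let $F$ be its fiber in $\cF$. Then $F$ is connective. We assume that $F$ is $j$-connective for some $j\geq0$, and we show that $\pi_jF=0$.

Let $P=\triv(\Sigma^{j-1}\bS)$, so that $\Map_\cC(P,C)$ is contractible. Apply Corollary~\ref{range}(2) to $\varphi_C$, with $n=1$ and $d=j-1$. It says that
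\[ *\simeq\Map_\cC(P,C)\longrightarrow\Map_\cF(P,F) \]
is surjective on $\pi_0$. The Frobenius of $P$ is zero and $\pi_{j-1}F=0$, so $\pi_0\Map_\cF(P,F)$ is the cokernel of $\varphi$ on $\pi_jF$. Hence $\varphi$ acts surjectively on $\pi_jF$.

On the other hand, there is an exact sequence of $\mathbb Z[\varphi]$-modules
\[ 0\to\operatorname{coker}(\varphi\mid\pi_{j+1}C)\to\pi_jF\to\ker(\varphi\mid\pi_jC)\to0. \]
So $\varphi^2=0$ on $\pi_jF$, and therefore $\pi_jF=0$. By induction $F=0$.
\end{proof}

For the last proof we recall a construction from \cite[\S3]{bb}. Let $A$ be a coalgebra over a field $k$ of characteristic $p$. Composing $A\to(A^{\otimes_kp})^{tC_p}$ with the projection to the coefficient of $t^0$ gives an operation $\mathfrak F$ from $\pi_iA$ to its Frobenius twist. One calls $\pi_iA$ \emph{solvable} if it is spanned by the elements with $\mathfrak F(v)=1\otimes v$. The homology of a space is solvable. Conversely, suppose that $k$ is separably closed and that $A$ is connective, with $\pi_0A=k$, $\pi_1A=0$ and all $\pi_iA$ solvable. Then $A\simeq k[X]$ for a simply connected $p$-complete space $X$, by \cite[Theorem 1.3]{bb}.

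\begin{proof}[Proof of Corollary~\ref{corD}]
By \cite[Theorem B]{riedel}, formally \'etale connective $\F_p$-coalgebras lift functorially to formally \'etale connective coalgebras over $\bS$. So $A\simeq\F_p\otimes(\bS\oplus C)$, where $\bS\oplus C$ is formally \'etale. Moreover $C$ is simply connected, since $\F_p\otimes C$ is. By Theorem~\ref{thmC}, the Frobenius $\varphi$ of $C$ is an equivalence.

We compare $\varphi$ with $\mathfrak F$. For $X\in\cD$, let $\lambda$ be the composite
\[ H_i(X;\F_p)\xrightarrow{\ \sim\ }H_i\bigl((X^{\otimes p})^{tC_p};\F_p\bigr)\to\pi_i\bigl((\F_p\otimes X)^{\otimes_{\F_p}p}\bigr)^{tC_p}\to H_i(X;\F_p), \]
whose last map is the coefficient of $t^0$. By construction $\mathfrak F=\lambda\circ H_i(\varphi)$ on the homology of any coalgebra. Homology classes are detected by maps to $\Sigma^i\F_p$, so the natural map $\lambda$ is multiplication by a scalar. This scalar is non-zero for $i\geq1$, because the homology of $S^i$ is solvable.

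Hence $\mathfrak F$ is bijective on the finite dimensional vector spaces $\pi_iA$. By Lang's theorem these become solvable over $\overline{\F}_p$, and the theorem of Bachmann--Burklund applies.
\end{proof}

\end{document}
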